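\documentclass[reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}{\operatorname*{avg}}

\title[Bi-Lipschitz and isomorphic classification of $L_p$-spaces]
{Bi-Lipschitz Unit Spheres and the Isomorphic Classification of Haagerup
Noncommutative $L_p$-Spaces, $1<p\ne2<\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the Haagerup $L_p$-spaces, $1<p\ne2<\infty$, of all properly
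infinite von Neumann algebras with separable predual, up to Banach space
isomorphism and up to bi-Lipschitz equivalence of their unit spheres. Both
relations hold exactly when each algebra embeds with expectation into a corner
of the direct sum of the other and its opposite. No injectivity is assumed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $S(X)$ denote the unit sphere of a normed space $X$. The following
question goes back to Tingley \cite{Tingley}.

\begin{problem}
Is every surjective isometry $S(X)\to S(Y)$ the restriction of a real-linear
isometry?
\end{problem}

Huang and Zhu \cite{HZ} answered it for Haagerup $L_p$-spaces,
$1<p\ne2<\infty$, and a positive solution for all Banach spaces has since
appeared \cite{OpenAI}. The linear isometry class of $L_p(\cM)$ is in turn the
Jordan isomorphism class of $\cM$, by Sherman's theorem \cite{Sherman}. At the
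other extreme, the spheres of all separable infinite-dimensional
noncommutative $L_p$-spaces are H\"older equivalent \cite{Ricard}. Between
these two lie the bi-Lipschitz and the isomorphic categories.

\subsection{The isomorphism problem for noncommutative
\texorpdfstring{$L_p$}{Lp}-spaces}

\begin{problem}\label{prob}
Let $1<p\ne2<\infty$. For which von Neumann algebras $\cM,\cN$ are $L_p(\cM)$
and $L_p(\cN)$ isomorphic? For which are their unit spheres bi-Lipschitz
equivalent?
\end{problem}

Haagerup, Rosenthal and Sukochev \cite{HRS} found the thirteen
infinite-dimensional isomorphism classes in the separable, injective,
semifinite case. They also showed that the injective factors of type
$\mathrm{III}_\lambda$, $0<\lambda\le1$, give a single class; see \cite{PX}
for a survey. Haagerup and Musat \cite{HM} proved that properly infinite
injective algebras with separable preduals have \emph{completely} isomorphic
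preduals if and only if each embeds in the other with a normal conditional
expectation. Recently Huang and Sukochev \cite{HS} separated type
$\mathrm{III}$ from semifinite algebras by the Banach space structure of
$L_p$. Gao, Huang and Zhu \cite{GHZ} then obtained continuum many classes among
injective type $\mathrm{III}$ algebras.

We solve Problem~\ref{prob} for all properly infinite algebras with separable
predual, injective or not. Write $\cN\prec\cM$ if $\cN$ is isomorphic to a
von Neumann subalgebra of a corner
\[
  e\bigl((\cM\oplus\cM^{\op})\ot B(\ell_2)\bigr)e
\]
which is the range of a faithful normal conditional expectation on that corner.

\begin{theorem}\label{thm:main}
Let $1<p\ne2<\infty$, and let $\cM,\cN$ be properly infinite von Neumann
algebras with separable preduals. The following are equivalent.
\begin{enumerate}
\item $S(L_p(\cM))$ and $S(L_p(\cN))$ are bi-Lipschitz equivalent.
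\item $L_p(\cM)$ and $L_p(\cN)$ are isomorphic Banach spaces.
\item $\cM\prec\cN$ and $\cN\prec\cM$.
\end{enumerate}
In particular, the classification does not depend on $p$.
\end{theorem}

The main step is a rigidity theorem for embeddings, in which the range need
not be complemented.

\begin{theorem}\label{thm:embed}
Let $2<p<\infty$. Let $\cN$ be properly infinite with separable predual, and
let $\cM$ be any von Neumann algebra. If $L_p(\cN)$ is real-linearly
isomorphic to a subspace of $L_p(\cM)$, then $\cN\prec\cM$. If $\cM$ is also
properly infinite, it follows that $L_s(\cN)$ is isometric to a contractively
complemented subspace of $L_s(\cM)$ for every $1\le s<\infty$.
\end{theorem}

\begin{corollary}\label{cor}
Let $1<p\ne2<\infty$, and consider properly infinite algebras with separable
predual.
\begin{enumerate}
\item Injectivity, semifiniteness and the Cowling--Haagerup constant of $\cM$
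are determined by the Banach space $L_p(\cM)$.
\item Two type $\mathrm{III}$ factors have isomorphic $L_p$-spaces if and only
if each is isomorphic or anti-isomorphic to a subfactor with faithful normal
expectation of the other.
\item Two injective type $\mathrm{III}$ factors have isomorphic $L_p$-spaces if
and only if their preduals are completely isomorphic.
\end{enumerate}
\end{corollary}

For example, let $R_\infty$ be the injective $\mathrm{III}_1$ factor. Then
$L_p(L(\mathbb F_2)\ot R_\infty)$ is not isomorphic to $L_p(R_\infty)$, and for
$p>2$ it does not even embed in it. By (3) and \cite[Theorem~1.2]{HM}, an
injective type $\mathrm{III}$ factor has the same $L_p$-space as $R_\infty$
exactly when its flow of weights has a normal invariant state. We do not treat
$p\le1$, uncomplemented embeddings for $p<2$, or algebras $\cN$ with a finite
summand.

We now outline the proof of Theorem~\ref{thm:embed}. Khintchine's inequality
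turns an embedding into a complete embedding $T$. We then average the forms
\[
  T(x)^*T(y)\qquad\text{and}\qquad T(x)T(y)^*
\]
over columns and rows of elements of $\cN$. As $\cN$ need not be injective, no
invariant mean is available. Instead we minimize a convex functional and use
uniform convexity. Averaging on the left gives a module map into an
ultrapower. Averaging on the right brings us back to an amplification of
$\cM\oplus\cM^{\op}$, and a last averaging produces the expectation.

The difficulty in type $\mathrm{III}$ is that a unitary $u\in\cN$ moves the
state at which the functional is evaluated. We replace $u$ by a unitary matrix
which almost commutes with the state and contains $u$ with weight about
$\eps$ (Lemma~\ref{lem:clock}). The resulting error is only $O(\eps^2)$, so
invariance under $u$ can be recovered as $\eps\to0$.

Several ideas are borrowed. Averaging over rows and passing to an extremal
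element is due to Christensen and Sinclair \cite{CS}. The use of both sides in
place of amenability was suggested by double ergodicity of Poisson boundaries
\cite{Kaimanovich,DP}. The matrices in Lemma~\ref{lem:clock} are truncations
of the usual embedding of $\cN$ in its continuous core \cite{Takesaki}, with a
slow cutoff of Mermin--Wagner type. The passage from a module map to an
expectation parallels \cite{JRS}.

\section{Preliminaries}

We refer to \cite{Terp,PX} for Haagerup $L_p$-spaces. Until the proof of
Theorem~\ref{thm:main}, we fix
\[
  2<p<\infty,\qquad r=p/2,\qquad 1/r+1/r'=1,\qquad q=\max\{2,r\}.
\]
Finite rectangular matrices over $L_s(\cM)$ carry the norm of
$L_s(\cM\ot B(\ell_2))$, and linear maps act on them entrywise. A complex-linear
map $T:L_p(\cN)\to L_p(\cM)$ is a \emph{complete embedding} if there are
$c,K>0$ with $c\|X\|_p\le\|TX\|_p\le K\|X\|_p$ for all such matrices $X$. A
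\emph{density} is an invertible positive diagonal scalar matrix of trace one.

The algebra $\cN$ always has separable predual. Fix a faithful normal state
$h\in L_1(\cN)$, with modular group $\sigma$, and put $x_0=h^{1/p}$. Let
$\cN_c$ be the $*$-algebra of elements with compact Arveson spectrum for
$\sigma$. For $a\in\cN_c$, the map $t\mapsto\sigma_t(a)$ extends to an entire
function, bounded on horizontal strips, and $x_0a=\sigma_{-i/p}(a)x_0$. The
unit ball of $\cN_c$ is strong$^*$ dense in that of $\cN$, and $\cN_cx_0$ is
dense in $L_p(\cN)$. Multiplication of a fixed element of $L_p$ by a bounded
strong$^*$ convergent net is norm continuous.

We use the following results, valid for arbitrary von Neumann algebras.

\begin{enumerate}
\item[(F1)] (\cite[Section~5]{PX}) There is $\gamma>0$, depending only on $r$,
such that
\begin{align*}
  \Bigl\|\frac{A+B}2\Bigr\|_r^q+\gamma\|A-B\|_r^q
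  &\le\frac{\|A\|_r^q+\|B\|_r^q}2 &&(A,B\in L_r),\\
  \|A+B\|_p^2+\|A-B\|_p^2&\le2\|A\|_p^2+2(p-1)\|B\|_p^2 &&(A,B\in L_p).
\end{align*}

\item[(F2)] (\cite{LP}, \cite[Section~6]{HJX}) For independent random signs
$\epsilon_i$, with constants depending only on $p$,
\[
  \mathbb E\Bigl\|\sum\epsilon_ix_i\Bigr\|_p\approx
  \max\Bigl\{\Bigl\|\sum x_i^*x_i\Bigr\|_r^{1/2},
             \Bigl\|\sum x_ix_i^*\Bigr\|_r^{1/2}\Bigr\}.
\]

\item[(F3)] (\cite{JS}) If $x,y\in L_p(\cM)$ and $y^*y\le C^2x^*x$, then
$y=ax$ for a unique $a\in\cM\ell(x)$, and $\|a\|\le C$. Here $\ell(x)$ is the
left support of $x$.

\item[(F4)] (\cite{Raynaud}) For an ultrafilter $\cU$ there is a von Neumann
algebra $\cM_\cU$ such that the ultrapowers $L_s(\cM)_\cU$ are isometric to
$L_s(\cM_\cU)$, $1\le s<\infty$, compatibly with products and adjoints.

\item[(F5)] (\cite[Theorem~IX.4.2]{Takesaki}, \cite[Section~5]{HJX}) A unital
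subalgebra which is invariant under the modular group of a faithful normal
state is the range of a faithful normal conditional expectation. The
$L_s$-space of the range of such an expectation is isometric to a
contractively complemented subspace of the ambient one, $1\le s<\infty$.

\item[(F6)] (\cite{HeMa}) If two separable reflexive real Banach spaces are
bi-Lipschitz equivalent, each is isomorphic to a complemented subspace of the
other.
\end{enumerate}
Finally, there are surjective linear isometries $x\mapsto x^\circ$ from
$L_s(\cM)$ to $L_s(\cM^{\op})$ which preserve adjoints and reverse products.

\section{Proof of the main result}

We consider bounded sesquilinear maps $L_p(\cN)\times L_p(\cN)\to L_r(\cM)$ of
two kinds. A \emph{column form} $Q$ is linear in the second variable, and a
\emph{row form} $B$ is linear in the first. They are extended to matrices by
\[
  Q(X,Y)_{jl}=\sum_iQ(x_{ij},y_{il}),\qquad
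  B(X,Y)_{il}=\sum_jB(x_{ij},y_{lj}),
\]
and we require $Q(X,X)\ge0$ and $B(X,X)\ge0$ for all $X$. The basic examples
are
\[
  Q_T(x,y)=T(x)^*T(y),\qquad B_T(x,y)=T(x)T(y)^*.
\]
Conversely, every form arises in this way after an amplification.

\begin{lemma}\label{lem:dilation}
Every column form equals $Q_T$ for some
$T:L_p(\cN)\to L_p(\cM\ot B(\ell_2))$, where $\cM$ is identified with the
corner $\cM\otimes e_{11}$. The same holds for row forms and $B_T$.
\end{lemma}

\begin{proof}
Choose $x_1,x_2,\dots$ with dense span and $\sum\|x_i\|_p<\infty$. Then
$G=[Q(x_i,x_j)]$ is a positive element of $L_r(\cM\ot B(\ell_2))$. For finite
sums put
\[
  T\Bigl(\sum\lambda_ix_i\Bigr)=G^{1/2}\Bigl(1\otimes\sum\lambda_ie_{i1}\Bigr).
\]
Then $T(x)^*T(y)=Q(x,y)\otimes e_{11}$, so $T$ is well defined and bounded.
For a row form, apply this to $Q(x,y)=B(x^*,y^*)$ and use
$x\mapsto T(x^*)^*$.
\end{proof}

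\begin{lemma}\label{lem:complete}
Let $\cN$ be properly infinite. If $L_p(\cN)$ embeds real-linearly in
$L_p(\cM)$, then it embeds completely in
$L_p((\cM\oplus\cM^{\op})\ot B(\ell_2))$.
\end{lemma}

\begin{proof}
If $T$ is a real-linear embedding, then
\[
  x\mapsto\bigl(T(x)-iT(ix),\ (T(x)+iT(ix))^*\bigr)
\]
is a complex-linear embedding in $L_p(\cM\oplus\cM)$. So we may assume that $T$
is complex linear. Let $(s_i)$ be isometries in $\cN$ with orthogonal ranges.
Below, the constants in $\approx$ depend only on $p$ and $T$.

Given a bounded sequence of forms $Q_i$, there are probability vectors
$\alpha^l$ with disjoint finite supports and $\max_i\alpha_i^l\to0$ such that
$\sum_i\alpha_i^lQ_i$ converges pointwise in norm. Indeed, by separability and
reflexivity a subsequence converges pointwise weakly. Mazur's theorem gives
convex blocks converging in norm, and we average long runs of these blocks.

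Put $\widehat T(x)=(T(x),T(x)^\circ)\in L_p(\cM\oplus\cM^{\op})$. Apply the
observation to $Q_i(x,y)=\widehat T(s_ix)^*\widehat T(s_iy)$, and write the
limit as $Q_{T'}$ by Lemma~\ref{lem:dilation}. For a column
$X=(x_1,\dots,x_n)^t$ let
\[
  y=\sum_{m=1}^n\sum_i\epsilon_i(\alpha_i^{l+m})^{1/2}s_ix_m.
\]
Then $y^*y=X^*X$, so $\|Ty\|_p\approx\|X\|_p$ for all signs. The two square
functions in (F2) for $Ty$ are the two components of the column square
function for $\widehat Ty$. Letting $l\to\infty$, we obtain
\begin{equation}\label{eq:columns}
  \|T'X\|_p\approx\|X\|_p\qquad\text{for all columns }X.
\end{equation}

Next apply the observation to the row forms $T'(xs_j^*)T'(ys_j^*)^*$. This
gives probability vectors $\beta^l$ and a limit $B_{T''}$. For a matrix $X$
with columns $X_1,\dots,X_n$ let
\[
  Y=\sum_{m=1}^n\sum_j\epsilon_j(\beta_j^{l+m})^{1/2}X_ms_j^*.
\]
This is a column with $YY^*=XX^*$, so $\|T'Y\|_p\approx\|X\|_p$ by
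\eqref{eq:columns}. Apply (F2) to $T'Y$ and let $l\to\infty$. The row term
tends to $\|T''X\|_p$. By \eqref{eq:columns}, the square of the column term is
at most a constant times
\[
  \Bigl\|\sum_{m,j}\beta_j^{l+m}s_jX_m^*X_ms_j^*\Bigr\|_r
  =\Bigl(\sum_{m,j}(\beta_j^{l+m})^r\|X_m\|_p^p\Bigr)^{1/r}\longrightarrow0.
\]
Hence $\|T''X\|_p\approx\|X\|_p$.
\end{proof}

For a finite column $v$ over $\cN$ with $v^*v=1$, and a finite row $w$ with
$ww^*=1$, put
\[
  Q^v(x,y)=Q(vx,vy),\qquad B^w(x,y)=B(xw,yw).
\]
Let $\cK(Q)$ and $\cK(B)$ be the closures of $\{Q^v\}$ and $\{B^w\}$ in the
topology of pointwise weak convergence.

\begin{lemma}\label{lem:hull}
Suppose that $c^2\|X\|_p^2\le\|B(X,X)\|_r\le K^2\|X\|_p^2$ for all rows $X$, or
for all matrices $X$. Then $\cK(B)$ is compact, convex and stable under
$B'\mapsto(B')^w$, and its elements satisfy the same bounds. The analogous
statement holds for column forms.
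\end{lemma}

\begin{proof}
We have $tB^w+(1-t)B^{w'}=B^{(\sqrt t\,w,\sqrt{1-t}\,w')}$, so $\{B^w\}$ is
convex. It is stable under the continuous maps $B'\mapsto(B')^w$. Each $B^w$
satisfies the bounds, because $X\mapsto[x_{ij}w]$ is isometric. If
$B'\in\cK(B)$, then $B'(X,X)$ lies in the norm closure of the convex set
$\{B^w(X,X)\}$, so $B'$ satisfies them too. Compactness follows from the
reflexivity of $L_r$.
\end{proof}

The next lemma supplies the matrices with which we test the minimizers. In it,
and in its applications, the constants in $O(\cdot)$ may depend on $F$ and
$\delta$, but not on $\eps$.

\begin{lemma}\label{lem:clock}
Let $F=-F$ be a finite set of self-adjoint elements of $M_2(\cN_c)$ containing
$0$, and let $\delta>0$. For each $0<\eps\le1$ there are a density $k\in M_d$
with $\|k^{-1}\|=O(1/\eps)$, an isometry $J\in M_{d,2}(\mathbb C)$, and
elements $U_a,A_a,D_a\in M_d(\cN)$, $a\in F$, such that:
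\begin{enumerate}
\item $U_a$ is unitary, $U_{-a}=U_a^*$, $U_0=A_0=1$, and
$D_a=D_a^*=-D_{-a}$;
\item $(x_0\otimes k^{1/p})U_a=A_a(x_0\otimes k^{1/p})$;
\item $\|D_a\|=O(\eps)$ and $\|A_a-U_a(1+D_a)\|=O(\eps^2)$;
\item $\|U_aJ-Je^{ia}\|\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ act entrywise on $M_2(\cN)$. Choose $0<t_0\le1$, and then
$W\ge1$, so that
\begin{equation}\label{eq:W}
  \sup_{|t|\le t_0}\|\sigma_t(a)-a\|^2+\frac{4\pi\|a\|^2}{Wt_0}\le\delta^2
  \qquad(a\in F).
\end{equation}
Fix smooth functions $\chi,g:\mathbb R\to[0,1]$, where $\chi=1$ on $[-1,1]$,
$\operatorname{supp}\chi\subset(-\pi,\pi)$, $g=1$ on $[-W,W]$ and
$\operatorname{supp}g\subset[-2W,2W]$.

Consider $L_2$ of the circle $\mathbb R/(2\pi/\eps)\mathbb Z$ with normalized
measure, and its basis $\omega_j(t)=e^{-ij\eps t}$. Define
$s\omega_j=j\eps\omega_j$, so that $(e^{i\tau s}\xi)(t)=\xi(t-\tau)$. Put
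$G=g(s)$ and $\mathcal C=\operatorname{span}\{\omega_j:|j\eps|\le2W\}$.
Identify $\mathbb C^d$ with $\mathbb C^2\otimes\mathcal C$, and let $k$ be the
multiple of $1\otimes e^s|_{\mathcal C}$ of trace one. Since $d=O(1/\eps)$, we
have $\|k^{-1}\|=O(1/\eps)$. The modular group of $h\otimes k$ is
$\Sigma_\tau=\sigma_\tau\otimes\operatorname{Ad}e^{i\tau s}$.

Fix $a\in F$. Let $f_\tau$ be the operator of multiplication by the periodic
function
\[
  f_\tau(t)=\sum_{l\in\mathbb Z}\chi\bigl(\eps(t-\tau)+2\pi l\bigr)\,
  \sigma_{t+2\pi l/\eps}(a),
\]
and put $H=Gf_0G\in M_d(\cN)$. This element is self-adjoint and linear in $a$,
and $\|H\|\le\|a\|$. Since $\sigma_\tau(f_0(t-\tau))=f_\tau(t)$, we have
$\Sigma_\tau(H)=Gf_\tau G$. At each $t$ at most one term of the sum is
nonzero. Hence $H'=G(\partial_\tau f_\tau|_{\tau=0})G$ is self-adjoint, and
\begin{equation}\label{eq:taylor}
  \|H'\|=O(\eps),\qquad
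  \|\Sigma_\tau(H)-H-\tau H'\|\le O(\eps^2)\,\tau^2\quad(\tau\in\mathbb R).
\end{equation}

The entries of $H$ are integrals of $\sigma_t(a)$ against scalar functions, and
$\|s|_{\mathcal C}\|\le2W$. So the Arveson spectrum of $H$ for $\Sigma$ lies in
an interval $[-R,R]$ independent of $\eps$. Choose a Schwartz function $\kappa$
with $\int\kappa(\tau)e^{i\lambda\tau}d\tau=e^{\lambda/p}$ for
$|\lambda|\le R+1$. Then $\int\kappa=1$ and $\int\tau\kappa(\tau)d\tau=-i/p$,
so \eqref{eq:taylor} gives
\begin{equation}\label{eq:analytic}
  \Sigma_{-i/p}(H)=\int\kappa(\tau)\Sigma_\tau(H)\,d\tau
  =H-\frac ipH'+O(\eps^2).
\end{equation}

\medskip
\noindent\textbf{Claim.} $\|[H,H']\|=O(\eps^2)$.

\noindent\emph{Proof of the claim.}
Identify the circle with $[-\pi/\eps,\pi/\eps)$. Let $\widetilde a$, $\chi_0$
and $\chi_1$ be the operators of multiplication by $\sigma_t(a)$,
$\chi(\eps t)$ and $\chi'(\eps t)$. They commute with one another, and
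$H=G\chi_0\widetilde aG$, $H'=-\eps G\chi_1\widetilde aG$. Therefore
\[
  [H,H']=-\eps\,G\widetilde a
  \bigl(\chi_0[G^2,\chi_1]-\chi_1[G^2,\chi_0]\bigr)\widetilde aG.
\]
Now $G^2=\int\theta(\tau)e^{i\tau s}d\tau$ for a Schwartz function $\theta$
depending only on $g$. The functions $\chi_0,\chi_1$ have Lipschitz constants
$O(\eps)$ on the circle. Thus $\|[G^2,\chi_j]\|=O(\eps)$, and the claim follows.

\medskip
Put $U_a=e^{iH}$, $A_a=\exp(i\Sigma_{-i/p}(H))$ and $D_a=H'/p$. Then (1) is
clear, and (2) follows by expanding the exponentials. By \eqref{eq:analytic}
and the claim,
\[
  A_a=e^{iH+D_a}+O(\eps^2)=e^{iH}e^{D_a}+O(\eps^2),
\]
which gives (3).

Finally, let $J=1\otimes\zeta$, where
$\zeta=n^{-1/2}\sum_{|j\eps|\le W}\omega_j$ and $n\ge W/\eps$ is the number of
terms. For $|t|\le\pi/\eps$ we have
$|\zeta(t)|^2\le\pi^2/(n\eps^2t^2)$. So the mass of $|\zeta|^2$ outside
$[-t_0,t_0]$ is at most $\pi/(Wt_0)$. Since $G\zeta=\zeta$, we have
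$HJ-Ja=G(f_0-a)J$, and this has norm at most $\delta$ by \eqref{eq:W}.
Duhamel's formula gives $\|e^{iH}J-Je^{ia}\|\le\|HJ-Ja\|\le\delta$.
\end{proof}

For a density $k\in M_d$ define
\[
  E_k:M_d(L_r(\cM))\to L_r(\cM),\qquad E_k(X)=\sum_ik_i^{1/r'}X_{ii}.
\]
By H\"older's inequality and $\sum_i\|X_{ii}\|_r^r\le\|X\|_r^r$, this is a
contraction. Also $E_k(Y\otimes k^{1/r})=Y$ and
$\|Y\otimes k^{1/r}\|_r=\|Y\|_r$. We write $\avg_a$ for the mean over $F$.

\begin{lemma}\label{lem:local}
In the setting of Lemma~\ref{lem:clock}, suppose that elements
$X_a\in M_d(L_r(\cM))$, $a\in F$, satisfy
\[
  \avg_a\|X_a\|_r^q\le\bigl\|E_k\bigl(\avg_aX_a\bigr)\bigr\|_r^q+O(\eps^2).
\]
Here $\cM$ may vary with $\eps$. Put $\xi=k^{-1/p}Je_1\in\mathbb C^d$. Then
$\|\xi^*(X_a-X_0)\xi\|_r\to0$ as $\eps\to0$, for every $a\in F$.
\end{lemma}

\begin{proof}
Let $Y=E_k(\avg_aX_a)\otimes k^{1/r}$. Since $E_k$ is a contraction,
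$\avg_a\|(X_a+Y)/2\|_r^q\ge\|Y\|_r^q$. Averaging the first inequality in (F1),
we get
\[
  \gamma\avg_a\|X_a-Y\|_r^q
  \le\tfrac12\bigl(\avg_a\|X_a\|_r^q-\|Y\|_r^q\bigr)=O(\eps^2).
\]
Hence $\|X_a-X_0\|_r=O(\eps^{2/q})$. On the other hand
$\|\xi\|^2=O(\eps^{-1/r})$, and $2/q>1/r$.
\end{proof}

Let $\cZ$ be the set of all matrices
\[
  z=(x_0\otimes k_0^{1/p})w,
\]
where $k_0\in M_n$ is a density, $w\in M_{n,m}(\cN)$, $ww^*=1$, and $n,m$ are
arbitrary. Each has norm one. For a column $v$ over $\cN$, we write $vz$ for
the matrix obtained by multiplying each entry of $z$ by $v$. For self-adjoint
$a\in M_2(\cN_c)$, let $v_a=e^{ia}e_1$ be the first column of $e^{ia}$.

\begin{theorem}\label{thm:outer}
If $L_p(\cN)$ embeds completely in $L_p(\cM)$, then there is a complete
embedding $T:L_p(\cN)\to L_p(\cM\ot B(\ell_2))$ with the following property.
For every finite set $F$ of self-adjoint elements of $M_2(\cN_c)$ and every
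$\delta>0$, there is $z\in\cZ$ such that
\[
  \|Q_T(v_az,v_az)-Q_T(z,z)\|_r\le\delta\qquad(a\in F).
\]
\end{theorem}

\begin{proof}
Let $T_0$ be the given complete embedding, with upper bound $K$. The function
\[
  V(Q)=\sup_{z\in\cZ}\|Q(z,z)\|_r
\]
is lower semicontinuous on the compact set $\cK(Q_{T_0})$. Let $Q$ minimize it.
By Lemmas~\ref{lem:dilation} and~\ref{lem:hull}, $Q=Q_T$ for a complete
embedding $T$ with the same bounds. Moreover,
\begin{equation}\label{eq:min}
  V(Q^v)\ge V(Q)\qquad\text{whenever }v^*v=1.
\end{equation}
For arbitrary columns $v,v'$ of the same length and $z\in\cZ$, the upper bound
gives
\begin{equation}\label{eq:lip}
  \|Q(vz,vz)-Q(v'z,v'z)\|_r\le K^2(\|v\|+\|v'\|)\|v-v'\|.
\end{equation}

We may assume that $0\in F=-F$. Apply Lemma~\ref{lem:clock}, and let $v$ be the
column obtained by stacking the columns $(k_i/|F|)^{1/2}A_ae_i$, for $a\in F$
and $i\le d$. We have $A_a^*A_a=1+2D_a+O(\eps^2)$, and the terms $D_a$ cancel
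in pairs. Hence
\[
  v^*v=\sum_ik_i\bigl(\avg_aA_a^*A_a\bigr)_{ii}=1+O(\eps^2).
\]
Apply \eqref{eq:min} to $v(v^*v)^{-1/2}$ and use \eqref{eq:lip}. For small
$\eps$ we find $z=(x_0\otimes k_0^{1/p})w\in\cZ$ with
\begin{equation}\label{eq:norming}
  \|Q(vz,vz)\|_r\ge V(Q)-O(\eps^2).
\end{equation}

Let $A_a$ and $U_a$ act trivially on the indices of $z$. By
Lemma~\ref{lem:clock}(2),
\[
  Z_a:=A_a(z\otimes k^{1/p})
  =\bigl(x_0\otimes(k_0\otimes k)^{1/p}\bigr)\,U_a(w\otimes1)\in\cZ.
\]
So $X_a=Q(Z_a,Z_a)$, viewed as a $d\times d$ matrix over $L_r(M_m(\cM))$,
satisfies $\|X_a\|_r\le V(Q)$. Its diagonal entries are
$k_i^{1/r}Q(A_ae_iz,A_ae_iz)$, and therefore
\[
  E_k\bigl(\avg_aX_a\bigr)=Q(vz,vz).
\]
By \eqref{eq:norming}, Lemma~\ref{lem:local} applies. With $\eta=Je_1$ we have
$\xi^*X_a\xi=Q(A_a\eta z,A_a\eta z)$ and $\xi^*X_0\xi=Q(z,z)$. Thus
\[
  \|Q(A_a\eta z,A_a\eta z)-Q(z,z)\|_r\longrightarrow0\qquad(\eps\to0).
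\]
By Lemma~\ref{lem:clock}(3),(4), $\|A_a\eta-Jv_a\|\le\delta+O(\eps)$. Since
$J$ is a scalar isometry, $Q(Jv_az,Jv_az)=Q(v_az,v_az)$. So \eqref{eq:lip}
gives the assertion, with $3K^2\delta$ in place of $\delta$, for small $\eps$.
\end{proof}

We call $T:L_p(\cN)\to L_p(\cM)$ a \emph{module map} if
\[
  Q_T(ax,y)=Q_T(x,a^*y)\qquad(a\in\cN,\ x,y\in L_p(\cN)).
\]
We call a row form $B$ \emph{balanced} if $B(xu,xu)=B(x,x)$ for all $x$ and all
unitaries $u\in\cN$. Polarizing in $x$ gives $B(xu,y)=B(x,yu^*)$. Since the
unitaries span $\cN$, a balanced form satisfies
\begin{equation}\label{eq:balanced}
  B(xa,y)=B(x,ya^*)\qquad(a\in\cN).
\end{equation}

\begin{theorem}\label{thm:inner}
Let $T:L_p(\cN)\to L_p(\cM)$ be a module map such that
$c\|X\|_p\le\|TX\|_p\le K\|X\|_p$ for all rows $X$, where $c>0$. Then
$\cK(B_T)$ contains a balanced form. Moreover, $\cN$ is isomorphic to the range
of a faithful normal conditional expectation on a corner of $\cM$.
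\end{theorem}

\begin{proof}
We first construct a $*$-homomorphism $\pi:\cN\to\cM$ with
$T(ax)=\pi(a)T(x)$. Choose $(x_i)$ as in Lemma~\ref{lem:dilation}, and let
$R_a$ be the infinite row $(T(ax_i))_i$. Its left support is at most
$f=\ell(R_1)$. The module property gives
\[
  \|a\|^2R_1^*R_1-R_a^*R_a=R_{a'}^*R_{a'}\ge0,
  \qquad a'=(\|a\|^2-a^*a)^{1/2}.
\]
By (F3), $R_a=\pi(a)R_1$ for a unique $\pi(a)\in f\cM f$. By density,
$T(ax)=\pi(a)T(x)$ for all $x$. Uniqueness shows that $\pi$ is linear and
multiplicative, and $R_a^*R_1=R_1^*R_{a^*}$ gives $\pi(a^*)=\pi(a)^*$.

It follows that every $B\in\cK(B_T)$ satisfies
\begin{equation}\label{eq:outer}
  B(ax,a'y)=\pi(a)B(x,y)\pi(a')^*.
\end{equation}
Choose $B\in\cK(B_T)$ for which $b=B(x_0,x_0)$ has least norm.

\medskip
\noindent\textbf{Claim.} The form $B$ is balanced.

\noindent\emph{Proof of the claim.}
Let $a_0\in\cN_c$ be self-adjoint. Apply Lemma~\ref{lem:clock} to
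$F=\{0,\pm(a_0\oplus0)\}$, and put
\[
  Z_a=(x_0\otimes k^{1/p})U_a,\qquad X_a=B(Z_a,Z_a),\qquad
  Y=b\otimes k^{1/r}.
\]
The entries $(k_i/|F|)^{1/2}(U_a)_{ij}$, listed over all $a,i,j$, form a row
$w$ with $ww^*=1$. By the minimality of $b$,
\begin{equation}\label{eq:lower}
  \bigl\|E_k\bigl(\avg_aX_a\bigr)\bigr\|_r=\|B^w(x_0,x_0)\|_r\ge\|b\|_r.
\end{equation}
On the other hand, $X_a=\pi(A_a)Y\pi(A_a)^*$ by Lemma~\ref{lem:clock}(2) and
\eqref{eq:outer}. Since $U_a$ is unitary, Lemma~\ref{lem:clock}(3) gives
\[
  \|X_{\pm a}\|_r=\|Y^{1/2}\pm\pi(D_a)Y^{1/2}\|_p^2+O(\eps^2).
\]
Hence $\|X_{\pm a}\|_r=\|b\|_r+O(\eps)$. By the second inequality in (F1),
\[
  \|X_a\|_r+\|X_{-a}\|_r\le2\|b\|_r+O(\eps^2).
\]
Taylor's formula for $t\mapsto t^q$ now yields
$\avg_a\|X_a\|_r^q\le\|b\|_r^q+O(\eps^2)$. Together with \eqref{eq:lower}, this
allows us to apply Lemma~\ref{lem:local}.

Take $a=a_0\oplus0$ and $\eta=Je_1$. Then $\xi^*X_0\xi=b$ and
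\[
  \xi^*X_a\xi=B(x_0\eta^*U_a,\,x_0\eta^*U_a).
\]
By Lemma~\ref{lem:clock}(4) for $-a$, the row $\eta^*U_a$ is within $\delta$ of
$e^{ia_0}\eta^*$, and $\eta$ is a scalar unit vector. Letting $\eps\to0$, we
obtain
\[
  \|B(x_0e^{ia_0},x_0e^{ia_0})-b\|_r\le2K^2\delta.
\]
Since $\delta$ is arbitrary, $B(x_0u,x_0u)=b$ for $u=e^{ia_0}$. Such unitaries
are strong$^*$ dense in the unitary group, so this holds for all unitaries $u$.
By \eqref{eq:outer}, $B(xu,xu)=B(x,x)$ for $x\in\cN x_0$, and hence for all
$x$. This proves the claim.

\medskip
For $a\in\cN_c$, \eqref{eq:balanced} gives $B(x_0a,x_0)=B(x_0,x_0a^*)$. By
\eqref{eq:outer} this reads $\pi(\sigma_{-i/p}(a))b=b\pi(\sigma_{i/p}(a))$, or
equivalently
\begin{equation}\label{eq:kms}
  \pi(a)b=b\,\pi(\sigma_{i/r}(a))\qquad(a\in\cN_c).
\end{equation}
Let $e$ be the support of $b$. By \eqref{eq:outer} and Lemma~\ref{lem:hull},
\[
  c\|ax_0\|_p\le\|\pi(a)b^{1/2}\|_p\le K\|ax_0\|_p\qquad(a\in\cN).
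\]
So $\rho(a)=\pi(a)e$ is injective, and strongly continuous on bounded sets. By
\eqref{eq:kms}, $\pi(a)e=e\pi(a)e$ for $a\in\cN_c$, and thus for all $a\in\cN$.
Hence $e$ commutes with $\pi(\cN)$, and $\rho:\cN\to e\cM e$ is a unital normal
injective $*$-homomorphism.

For $a\in\cN_c$ consider
\[
  \Phi(\lambda)=b^{\lambda}\rho(\sigma_{i\lambda/r}(a))\,b^{1-\lambda}
  \in L_r(\cM),\qquad0\le\operatorname{Re}\lambda\le1.
\]
This function is bounded and weakly continuous on the strip, and analytic in
its interior. By \eqref{eq:kms}, $\Phi(1+it)=\Phi(it)$. So $\Phi$ extends to a
bounded periodic entire function, and is constant. The equality
$\Phi(irt)=\Phi(0)$ gives
\[
  b^{irt}\rho(\sigma_{-t}(a))b^{-irt}=\rho(a).
\]
Thus $\rho(\cN)$ is invariant under the modular group of the faithful normal
functional $b^r$ on $e\cM e$. The conclusion follows from (F5).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
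Put $\cM_1=(\cM\oplus\cM^{\op})\ot B(\ell_2)$, and note that
$\cM_1\ot B(\ell_2)\cong\cM_1$. By Lemma~\ref{lem:complete}, there is a
complete embedding $T:L_p(\cN)\to L_p(\cM_1)$ with the property in
Theorem~\ref{thm:outer}. For each pair $\iota=(F,\delta)$ choose
$z_\iota=(x_0\otimes k_\iota^{1/p})w_\iota$ as in that theorem. Let $\cU$ be an
ultrafilter containing the tails of the directed set of these pairs. By (F4) we
can define
\[
  T_\infty(x)=\Bigl(T\bigl((x\otimes k_\iota^{1/p})w_\iota\bigr)\Bigr)_\cU
  \in L_p\bigl((\cM_1\ot B(\ell_2))_\cU\bigr).
\]
The maps $x\mapsto(x\otimes k_\iota^{1/p})w_\iota$ are isometric on rows. So
$T_\infty$ has the same upper and lower bounds on rows as $T$.

{\bf Step 1: $T_\infty$ is a module map.}
Let $Q=Q_{T_\infty}$. By construction, $Q(v_ax_0,v_ax_0)=Q(x_0,x_0)$ for all
self-adjoint $a\in M_2(\cN_c)$. For $m\in\cN_c$ and real $t$, take
\[
  a=t\begin{pmatrix}0&m^*\\m&0\end{pmatrix},\qquad
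  v_a=\begin{pmatrix}1-t^2m^*m/2\\itm\end{pmatrix}+O(t^3).
\]
Comparing the coefficients of $t^2$, we get $Q(mx_0,mx_0)=\Lambda(m^*m)$, where
$\Lambda$ is the linear map
\[
  \Lambda(y)=\tfrac12\bigl(Q(x_0,yx_0)+Q(y^*x_0,x_0)\bigr).
\]
By polarization, $Q(mx_0,m'x_0)=\Lambda(m^*m')$ for $m,m'\in\cN_c$. So
$Q(ax,y)=Q(x,a^*y)$ for $a\in\cN_c$ and $x,y\in\cN_cx_0$. The general case
follows by continuity.

{\bf Step 2: $\cK(B_T)$ contains a balanced form.}
Fix $\delta>0$ and finitely many pairs $(x,u)$, with $x\in L_p(\cN)$ and
$u\in\cN$ unitary. By Theorem~\ref{thm:inner}, $\cK(B_{T_\infty})$ contains a
balanced form. By Mazur's theorem there is a row $w=(w_j)$ with $ww^*=1$ such
that, for all the given pairs,
\[
  \|B_{T_\infty}^w(xu,xu)-B_{T_\infty}^w(x,x)\|_r<\delta.
\]
Since products in the ultrapower are computed termwise, there is an index
$\iota$ for which the same inequalities hold for the form
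\[
  B'(x,y)=\sum_jB_T\bigl((xw_j\otimes k_\iota^{1/p})w_\iota,\,
  (yw_j\otimes k_\iota^{1/p})w_\iota\bigr).
\]
Let $w'$ be the row with entries $(k_\iota)_i^{1/2}\,w_j\,(w_\iota)_{il}$. Then
$w'w'^*=1$ and $E_{k_\iota}\circ B'=B_T^{w'}$. As $E_{k_\iota}$ is a
contraction,
\[
  \|B_T^{w'}(xu,xu)-B_T^{w'}(x,x)\|_r<\delta
\]
for all the given pairs. The corresponding non-strict inequalities define
closed subsets of the compact set $\cK(B_T)$, and we have shown that these have
the finite intersection property. Any $B$ in their intersection is balanced.

{\bf Step 3: conclusion.}
The form $B$ takes values in $L_r(\cM_1)$. By Lemma~\ref{lem:dilation} there is
$T_1:L_p(\cN)\to L_p(\cM_1\ot B(\ell_2))$ with
\[
  T_1(x)^*T_1(y)=B(x^*,y^*).
\]
For every matrix $X$ we have $\|T_1X\|_p^2=\|B(X^*,X^*)\|_r$. So $T_1$ is a
complete embedding, by Lemma~\ref{lem:hull}. It is a module map by
\eqref{eq:balanced}. The second assertion of Theorem~\ref{thm:inner}, applied
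to $T_1$, gives $\cN\prec\cM$.

If $\cM$ is properly infinite, then $\cM\cong\cM\ot B(\ell_2)$. So
$L_s(\cM_1)$ is isometric to $L_s(\cM)\oplus_sL_s(\cM)$, which is isometric to
a contractively complemented subspace of $L_s(\cM)$. The last assertion of the
theorem therefore follows from $\cN\prec\cM$ and (F5).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Now let $1<p\ne2<\infty$.

(3)$\Rightarrow$(2). By the preceding paragraph, each of $X=L_p(\cM)$ and
$Y=L_p(\cN)$ is isomorphic to a complemented subspace of the other. Since
$\cM\cong\cM\ot B(\ell_2)$, the space $\ell_p(X)$ is isomorphic to a
complemented subspace of $X$. Pe\l czy\'nski's decomposition method gives first
$X\cong\ell_p(X)$, and then $X\cong Y$.

(2)$\Rightarrow$(1). If $T$ is an isomorphism, then $x\mapsto Tx/\|Tx\|_p$ is a
bi-Lipschitz bijection between the spheres.

(1)$\Rightarrow$(3). For unit vectors $x,y$ in a normed space and $s\ge t\ge0$,
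\[
  \tfrac13\bigl(s-t+t\|x-y\|\bigr)\le\|sx-ty\|\le s-t+t\|x-y\|.
\]
Hence the radial extension of a bi-Lipschitz bijection between the spheres is a
bi-Lipschitz bijection between the spaces. By (F6), each space is real-linearly
isomorphic to a complemented subspace of the other. By duality the same is true
for the conjugate exponent $p'$. Apply Theorem~\ref{thm:embed} in both
directions, with the exponent $\max\{p,p'\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) Injectivity, semifiniteness and upper bounds on the Cowling--Haagerup
constant pass from $\cM$ to $(\cM\oplus\cM^{\op})\ot B(\ell_2)$. They also pass
to corners and to ranges of faithful normal conditional expectations (for
semifiniteness, see \cite{Tomiyama}). Now use Theorem~\ref{thm:main}.

(2) Let $\cN\prec\cM$, where both are type $\mathrm{III}$ factors, and let $E$
be the expectation onto $\cN$. Choose a minimal central projection $z$ of the
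corner on which $E$ is defined. Its central summand is isomorphic to $\cM$ or
to $\cM^{\op}$. Since $\cN$ is a factor, $E(z)$ is a positive scalar. Thus
$x\mapsto E(z)^{-1}E(x)z$ is a faithful normal conditional expectation of that
summand onto $\cN z\cong\cN$. The converse is immediate from the definition of
$\prec$.

(3) By the classification of injective factors, each of them is
anti-isomorphic to itself. So the condition in (2) says that each factor embeds
in the other with a normal conditional expectation. Faithfulness is no
restriction here, since one can cut down by the support of the expectation. By
\cite[Section~2]{HM}, this condition is equivalent to complete isomorphism of
the preduals.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CS} E. Christensen and A. M. Sinclair, \emph{Module mappings into von
Neumann algebras and injectivity}, Proc. London Math. Soc. (3) \textbf{71}
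(1995), 618--640.

\bibitem{DP} S. Das and J. Peterson, \emph{Poisson boundaries of
$\mathrm{II}_1$ factors}, Compos. Math. \textbf{158} (2022), 1746--1776.

\bibitem{GHZ} C. Gao, J. Huang and Y. Zhu, \emph{Banach isomorphism between
separable $L_p$-spaces, $1\le p\ne2<\infty$, associated with hyperfinite type
III von Neumann algebras}, arXiv:2611.13507.

\bibitem{HJX} U. Haagerup, M. Junge and Q. Xu, \emph{A reduction method for
noncommutative $L_p$-spaces and applications}, Trans. Amer. Math. Soc.
\textbf{362} (2010), 2125--2165.

\bibitem{HM} U. Haagerup and M. Musat, \emph{Classification of hyperfinite
factors up to completely bounded isomorphism of their preduals}, J. Reine
Angew. Math. \textbf{630} (2009), 141--176.

\bibitem{HRS} U. Haagerup, H. P. Rosenthal and F. A. Sukochev, \emph{Banach
embedding properties of non-commutative $L^p$-spaces}, Mem. Amer. Math. Soc.
\textbf{163} (2003), no.~776.

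\bibitem{HeMa} S. Heinrich and P. Mankiewicz, \emph{Applications of ultrapowers
to the uniform and Lipschitz classification of Banach spaces}, Studia Math.
\textbf{73} (1982), 225--251.

\bibitem{HS} J. Huang and F. Sukochev, \emph{$L_p$-spaces, $0\le p\ne2<\infty$,
associated with type III and semifinite von Neumann algebras are not
isomorphic}, arXiv:2610.11055.

\bibitem{HZ} J. Huang and Y. Zhu, \emph{Tingley's problem for Haagerup
noncommutative $L_p$-spaces, $1<p\ne2<\infty$}, arXiv:2608.30131.

\bibitem{JRS} M. Junge, Z.-J. Ruan and D. Sherman, \emph{A classification for
2-isometries of noncommutative $L_p$-spaces}, Israel J. Math. \textbf{150}
(2005), 285--314.

\bibitem{JS} M. Junge and D. Sherman, \emph{Noncommutative $L^p$ modules}, J.
Operator Theory \textbf{53} (2005), 3--34.

\bibitem{Kaimanovich} V. A. Kaimanovich, \emph{Double ergodicity of the Poisson
boundary and applications to bounded cohomology}, Geom. Funct. Anal.
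\textbf{13} (2003), 852--861.

\bibitem{LP} F. Lust-Piquard, \emph{In\'egalit\'es de Khintchine dans $C_p$
$(1<p<\infty)$}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{303} (1986),
289--292.

\bibitem{OpenAI} OpenAI, \emph{A positive solution to Tingley's problem},
preprint, September 2026.

\bibitem{PX} G. Pisier and Q. Xu, \emph{Non-commutative $L^p$-spaces}, Handbook
of the Geometry of Banach Spaces, Vol.~2, North-Holland, 2003, 1459--1517.

\bibitem{Raynaud} Y. Raynaud, \emph{On ultrapowers of non commutative $L_p$
spaces}, J. Operator Theory \textbf{48} (2002), 41--68.

\bibitem{Ricard} \'E. Ricard, \emph{H\"older estimates for the noncommutative
Mazur maps}, Arch. Math. \textbf{104} (2015), 37--45.

\bibitem{Sherman} D. Sherman, \emph{Noncommutative $L^p$ structure encodes
exactly Jordan structure}, J. Funct. Anal. \textbf{221} (2005), 150--166.

\bibitem{Takesaki} M. Takesaki, \emph{Theory of Operator Algebras II},
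Springer, 2003.

\bibitem{Terp} M. Terp, \emph{$L^p$ spaces associated with von Neumann
algebras}, Notes, Copenhagen University, 1981.

\bibitem{Tingley} D. Tingley, \emph{Isometries of the unit sphere}, Geom.
Dedicata \textbf{22} (1987), 371--378.

\bibitem{Tomiyama} J. Tomiyama, \emph{On the projection of norm one in
$W^*$-algebras, III}, T\^ohoku Math. J. \textbf{11} (1959), 125--129.

\end{thebibliography}

\end{document}
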